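\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Map}{\operatorname{Map}}

\begin{document}

\title[Undetected Legendrian spheres]{Legendrian spheres that generating families and augmentations cannot detect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that generating families, the Legendrian contact homology DGA, and microlocal sheaves detect neither the unknot nor looseness for Legendrian surfaces in $\R^5$. First, we construct infinitely many pairwise non-isotopic Legendrian spheres with the same DGA (up to quasi-isomorphism), the same sheaves of spectra, and the same space of generating families as the standard unknot. Second, we construct a non-loose Legendrian sphere that has acyclic DGA and carries no non-zero sheaf, even of spectra. Both kinds of example are distinguished by the degree $2$ cohomology class of the complement that is dual to the meridian. We use this class to twist symplectic cohomology, or to deform the symplectic form, in fillings of the contact $(+1)$-surgery.
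\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

There are three standard sources of rigidity for a Legendrian submanifold of a $1$-jet space: generating families, the differential graded algebra (DGA) of Legendrian contact homology (LCH), and microlocal sheaves. For surfaces, Rutherford and Sullivan \cite{RS1} characterized augmentations of the DGA in terms of $2$-parameter families of Morse complexes, and deduced that a tame at infinity generating family produces an augmentation. They asked how much closer these structures can be brought to each other and to sheaves.

Much of this is now understood, and the three theories turn out to be governed by one object. Augmentations of surfaces give sheaves \cite{RS2}. The DGA of a sphere can be recovered from its sheaf category \cite{BEE,EL,GPS}. Courte and Shende \cite{CS} have shown that generating families are classified by sheaves of spectra together with tangential data.

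This leaves the question of how much that object knows about the Legendrian. There are two basic test cases.
\begin{enumerate}
\item If a Legendrian sphere has the invariants of the standard unknot, is it the standard unknot?
\item If all of its invariants vanish, is it loose in the sense of Murphy \cite{Mu}, and hence subject to an $h$-principle?
\end{enumerate}
In this article, we answer both questions in the negative for surfaces in $\R^5$.

\subsection{Overview of results}

Let $U\subset \R^5=J^1\R^2$ be the standard Legendrian $2$-sphere, whose front is a flying saucer. Throughout, $\cC$ denotes either the category of spectra or the derived category of a commutative ring. For a closed Legendrian $L\subset\R^5$, let $\Sh(L;\cC)$ be the category of compactly supported $\cC$-valued sheaves on $\R^3$ whose microsupport at infinity lies in $L$. Tame generating families are understood as in \cite{CS}. Note that the classical invariants do not distinguish any two Legendrian spheres in $\R^5$; see \cite{EES}.

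\begin{theorem}\label{thm:unknot}
There are Legendrian spheres $L_k\subset\R^5$, $k\geq1$, with the following properties.
\begin{enumerate}
\item For every $\cC$, the microstalk functor $\Sh(L_k;\cC)\to\cC$ is an equivalence, as it is for $U$.
\item Over every field, the LCH DGA of $L_k$ is quasi-isomorphic to that of $U$.
\item The space of tame generating families of $L_k$ is homotopy equivalent to that of $U$. In particular, it is non-empty.
\item $L_k$ bounds an exact Lagrangian disk in the standard ball $B^6$.
\end{enumerate}
No $L_k$ is Legendrian isotopic to $U$, and no two of $L_1,L_2,L_4,L_8,\ldots$ are Legendrian isotopic.
\end{theorem}

\begin{theorem}\label{thm:loose}
There is a non-loose Legendrian sphere $L\subset\R^5$ such that $\Sh(L;\cC)=0$ for every $\cC$. Its LCH DGA is acyclic over every field, and it has no tame generating family.
\end{theorem}

Attaching a handle along $L$ gives the corresponding statement for Weinstein domains.

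\begin{corollary}\label{cor:flex}
There is a non-flexible Weinstein structure on $S^3\times D^3$ whose category of microsheaves is zero for every $\cC$ and every choice of Maslov data.
\end{corollary}

Both theorems rest on one observation. The meridian of a surface in $\R^5$ is a $2$-sphere, so the complement carries a class in $H^2$ that does not extend over $\R^5$. None of the invariants above makes use of this class, but it survives in the contact $(+1)$-surgery on the sphere. For Theorem \ref{thm:unknot}, we use it to twist the symplectic cohomology of fillings of the surgery by roots of unity. For Theorem \ref{thm:loose}, we build a non-exact weak filling of the surgery in this class.

Question (2) has been studied before. For knots in $\R^3$, Sivek \cite{Siv} found non-destabilizable examples with acyclic DGA. In higher dimensions, the question for the DGA is the subject of Ekholm's article \cite{Ek}, which should be read with its corrigendum. Lazarev and Sylvan \cite{LS} constructed non-loose spheres of high dimension whose invariants vanish in prescribed characteristics; these are detected by changing the coefficients. Closest to this article is the work of Murphy and Siegel \cite{MS,Sie}, which builds on \cite{May,Ha}. They found non-flexible Weinstein domains with vanishing symplectic cohomology, detected by twisting with a cohomology class of the domain. Neither a change of coefficients nor a twist of the ambient space detects the spheres above.

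We borrow two ideas from that line of work. The first is Seidel's discovery \cite{Se} that a squared Dehn twist of $T^*S^2$ becomes Hamiltonian after a non-exact deformation. The second is the subflexibilization of \cite{MS}. The sphere $K$ of Section \ref{sec:cone} is modelled on the attaching sphere of Maydanskiy's manifold \cite{May}, and connected sum with $K$ is our substitute for their construction.

Some questions remain open.
\begin{itemize}
\item[(i)] We do not know whether there are infinitely many spheres as in Theorem \ref{thm:loose}, or whether all of the $L_k$ are distinct.
\item[(ii)] Our arguments use that the meridian is $2$-dimensional, and do not apply to Legendrians of higher dimension.
\item[(iii)] It would be useful to have a version of the Morse complex $2$-families of \cite{RS1} that incorporates the meridian class.
\end{itemize}

\subsection{Organization}
Section \ref{sec:background} collects the results we quote, and reduces the statements about DGAs and generating families to statements about sheaves. Section \ref{sec:cone} introduces a Legendrian sphere $K\subset J^1S^2$ with a single cone point, from which all examples are built. In Section \ref{sec:weak}, we show that regluing by a squared Dehn twist preserves suitable weak fillings. Theorem \ref{thm:loose} and Corollary \ref{cor:flex} are proved in Section \ref{sec:nonloose}, and Theorem \ref{thm:unknot} in Section \ref{sec:knotted}.

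\section{Background}\label{sec:background}

Contact manifolds have dimension $5$ and Weinstein domains have dimension $6$, unless stated otherwise. We view $\R^5$ as the complement of a point in $S^5=\partial B^6$. For a link of Legendrian spheres $S\subset\partial X$, we write $X[S]$ for the result of attaching Weinstein handles along $S$.

\subsection{Loose Legendrians and flexible domains}

Call a Legendrian arc in a Darboux $3$-ball a \emph{fish} if its front consists of one loop, with one crossing and one cusp. A connected Legendrian surface is \textbf{loose} if, in some chart, it is the product of a fish with the zero section of $\{|q|,|p|\le1\}\subset T^*\R$, where the Reeb chord of the fish is sufficiently short. A Weinstein domain is \textbf{flexible} if, up to Weinstein homotopy, it is obtained from a subcritical domain by successively attaching handles along loose spheres. We use the following facts.

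\begin{itemize}
\item[(L1)] Formally isotopic loose Legendrians are Legendrian isotopic. In a contact manifold with $c_1=0$, every class in $\pi_2$ is represented by a loose Legendrian sphere \cite{Mu}.
\item[(L2)] A Legendrian sphere that meets the belt sphere of a Weinstein $2$-handle transversally in one point is loose \cite[Proposition 2.9]{CM}.
\item[(L3)] Any smooth handle decomposition of a flexible domain with indices at most $3$ is realized by a flexible presentation. In particular, a contractible flexible domain is deformation equivalent to $B^6$ \cite[Chapter 14]{CE}.
\end{itemize}

\subsection{Contact surgery and weak fillings}\label{sec:surgery}

Write $J^1S^2=T^*S^2\times\R$ with contact form $\alpha=dz+\lambda$, where $\lambda=-y\,dx$. Let $|u|$ be the length of $u\in T^*S^2$ in the round metric. For small $r>0$, fix a smooth function $\rho:[0,\infty)\to\R$ with
\begin{equation}\label{eq:rho}
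\rho'=2\pi\ \text{ on }[0,r/2],\qquad 0\le\rho'\le2\pi,\qquad \rho=0\ \text{ on }[r,\infty).
\end{equation}
The time one maps of $\pm\frac12\rho(|u|)$ extend over the zero section and give the Dehn twist $\tau$ and its inverse. Each power $\psi$ of $\tau$ lifts to a strict contactomorphism
\[
\widehat\psi(u,z)=(\psi(u),z+f(u)),\qquad f=O(r),\qquad f=0\ \text{ for }|u|\ge r.
\]

Let $S\subset Y$ be a Legendrian sphere with standard neighborhood $N=\{|u|\le 2r,\ |z|\le 1/2\}$. Cut $N$ along $z=0$ and reglue by $\widehat\psi$, trimming or extending the upper side by $O(r)$ so that it fits. The choices $\psi=\tau^{\pm1}$ give \textbf{Legendrian surgery} $Y_-(S)$, which is the effect of a Weinstein handle, and \textbf{contact $(+1)$-surgery} $Y_+(S)$; see \cite{CMP}. We call regluing by $\tau^{\pm2}$ a \textbf{double twist} along $S$. The results depend only on the Legendrian isotopy class of $S$, since $\mathrm{Diff}(S^2)\simeq O(3)$. Regluings along parallel copies of $S$ compose. Thus $Y_+(S)$ and $Y_-(S)$ differ by a double twist along a Reeb push-off of $S$.

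Let
\[
E=D^*S^2\times D^2,
\]
a subcritical domain with one $0$-handle and one $2$-handle. Its boundary is the open book with page $D^*S^2$ and trivial monodromy. Attaching a handle along the zero section of a page gives $B^6$, and the zero section of any other page becomes $U$. Hence
\begin{equation}\label{eq:plusU}
S^5_+(U)=\partial E.
\end{equation}

A compact symplectic manifold $(W,\omega)$ with oriented boundary $Y$ is a \textbf{weak filling} of $(Y,\ker\alpha)$ if $\alpha\wedge(\omega+t\,d\alpha)^2>0$ on $Y$ for all $t\ge0$; see \cite{MNW}. This condition is open in $\omega$.

\begin{itemize}
\item[(W1)] Given a weak filling, a contact form $\alpha$, and a closed $2$-form $\eta$ cohomologous to $\omega|_Y$, the form $\omega$ extends symplectically to $W\cup([0,\infty)\times Y)$ so that it equals $\eta+d(t\alpha)$ for large $t$ \cite[Lemma 2.10]{MNW}.
\item[(W2)] If $S$ is loose, then $Y_+(S)$ has no weak filling.
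\end{itemize}
To obtain (W2), note that $Y_+(S)$ is overtwisted by \cite[Theorem 1.1]{CMP}. It therefore contains a plastikstufe $D^2\times S^1$ \cite{BEM}, on which every closed $2$-form is exact. This excludes semipositive weak fillings \cite[Section 4]{MNW}, and all symplectic $6$-manifolds are semipositive.

\subsection{Sheaves}

A \textbf{polarization} of a Weinstein domain $X$ is a real vector bundle $\mathfrak p$ with a stable isomorphism $\mathfrak p\otimes\C\cong TX$. If $X$ is contractible, it is unique up to homotopy. If $X$ is homotopy equivalent to a wedge of $2$-spheres and $c_1(X)=0$, polarizations are classified by $w_2(\mathfrak p)$, and every value occurs. This is because $\pi_2(U/O)\to\pi_2(BO)$ is an isomorphism.

Let $X$ be polarized and let $\Lambda\subset\partial X$ be a Legendrian link. The relative core of $(X,\Lambda)$ is the union of the core of $X$ and the Liouville cone on $\Lambda$. Nadler and Shende \cite{NS} equip it with a sheaf of categories of microsheaves, whose global sections we denote by $\Sh(X,\Lambda)$. We suppress $\cC$, and omit $\Lambda$ if it is empty. On the smooth Lagrangian part of the relative core, microsheaves are twisted local systems, and their stalks are called \textbf{microstalks}. Supports of microsheaves are coisotropic. We need the following.

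\begin{itemize}
\item[(S1)] The category $\Sh(X,\Lambda)$, with its microstalk functors along $\Lambda$, is invariant under Weinstein homotopy and Legendrian isotopy \cite[Theorem 1.3 and Remark 1.4]{NS}.
\item[(S2)] For $L\subset\R^5$, we have $\Sh(B^6,L)\simeq\Sh(L;\cC)$. For $\Lambda$ in a standard neighborhood $J^1S^2\subset\partial E$ of the zero section of a page, $\Sh(E,\Lambda)$ is the category of compactly supported sheaves on $S^2\times\R$ with microsupport at infinity in $\Lambda$, twisted by the $\pm1$-gerbe $w_2(\mathfrak p)$.
\item[(S3)] Over a field, the compact objects of $\Sh(X)$ form the opposite of the split-closed wrapped Fukaya category with background class $w_2(\mathfrak p)$, and cocores corepresent microstalks \cite[Theorem 1.4]{GPS}.
\end{itemize}
Statement (S2) follows from (S1) by giving the $D^2$ factor a Liouville form whose core is a segment $I$. For $E$, the relative core is then the zero section of $T^*(S^2\times I)$ together with the conormal cone of the front, and microsheaves vanish near the free boundary $S^2\times\partial I$. The case of $B^6$ is the same with a disk in place of $S^2$; cf.\ \cite[Section 6]{GPS}.

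\begin{definition}
A component $A$ of $\Lambda$ is \textbf{invisible} if every object of $\Sh(X,\Lambda)$ has zero microstalk along $A$.
\end{definition}

\begin{lemma}\label{lem:calculus}
\begin{enumerate}
\item If $A$ is a Legendrian sphere disjoint from $\Lambda$, then
\[
\Sh(X[A],\Lambda)=\Sh(X,A\cup\Lambda)\times_{\Loc(A)}\Loc(D^3).
\]
If $A$ is invisible in $A\cup\Lambda$, then $\Sh(X[A],\Lambda)=\Sh(X,A\cup\Lambda)=\Sh(X,\Lambda)$.
\item For a boundary connected sum,
\begin{align*}
\Sh(X_1\natural X_2,\Lambda_1\sqcup\Lambda_2)&=\Sh(X_1,\Lambda_1)\times\Sh(X_2,\Lambda_2),\\
\Sh(X_1\natural X_2,\Lambda_1\#\Lambda_2)&=\Sh(X_1,\Lambda_1)\times_{\cC}\Sh(X_2,\Lambda_2).
\end{align*}
In the second line, the $1$-handle is attached at points of $\Lambda_1$ and $\Lambda_2$, and the fiber product is over the microstalks at these points.
\item A component that is loose in the complement of the other components is invisible. If $X$ is flexible, then $\Sh(X)=0$.
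\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the relative core of $(X[A],\Lambda)$ is that of $(X,A\cup\Lambda)$ with a smooth Lagrangian disk glued along $A$. The formula is the sheaf property, and the second statement follows from it.

In the first line of (2), the two relative cores are joined by an arc, which cannot support a microsheaf. In the second, they are joined by the Lagrangian $1$-handle $D^1\times\R^2$ in the Weinstein $1$-handle $T^*D^1\times\C^2$, and we apply the sheaf property again.

For (3), let $S_0\subset\R^5$ be a loose sphere that is formally isotopic to $U$ and whose front contains the product of a zigzag with an interval. A sheaf gives three composable maps $a,b,c$ across the three sheets of the zigzag. The two cusps force $ba$ and $cb$ to be invertible, so $a,b,c$ are invertible; cf.\ \cite{STZ}. The microstalk therefore vanishes, and $\Sh(B^6,S_0)=0$. By (L1), a loose component $A$ is isotopic to $A\#S_0$ in the complement of the others, so it is invisible by (2). Finally, a subcritical core has dimension at most $2$ and supports no microsheaf. The claim for flexible domains now follows from (1).
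\end{proof}

\subsection{From sheaves to DGAs and generating families}

\begin{proposition}\label{prop:translate}
Let $L\subset\R^5$ be a Legendrian sphere and let $\mathbb F$ be a field.
\begin{enumerate}
\item If $\Sh(L;\cC)=0$ for all $\cC$, then the DGA of $L$ over $\mathbb F$ is acyclic, and $L$ has no tame generating family.
\item If the microstalk functor $\Sh(L;\cC)\to\cC$ is an equivalence for all $\cC$, then the DGA of $L$ over $\mathbb F$ is quasi-isomorphic to that of $U$, and the spaces of tame generating families of $L$ and $U$ are homotopy equivalent.
\end{enumerate}
\end{proposition}

\begin{proof}
By the surgery formula \cite{BEE,EL}, the DGA is quasi-isomorphic to the wrapped Floer algebra of the cocore of $B^6[L]$. By (S3), it is thus determined by $\Sh(B^6[L])$ and the microstalk functor on the core of the handle. We compute these with Lemma \ref{lem:calculus} (1).

In case (1), the category is zero, so the DGA is acyclic. A tame generating family would give a sheaf with invertible microstalk \cite{CS}, so there is none.

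In case (2), let $F$ be the sheaf whose microstalk is the unit of $\cC$. Every object has the form $F\otimes M$ with $M\in\cC$. Over $\mathbb F$, a rank one local system on $S^2$ is constant. Hence $\Sh(B^6[L])=\Loc(D^3)\times_{\Loc(S^2)}\Loc(D^3)=\Loc(S^3)$, and the microstalk is the stalk. This is independent of $L$, and applies to $U$.

Now let $\cC$ be spectra. By \cite[Theorem 1]{CS}, the space of tame generating families is the homotopy fiber product of two spaces: the null-homotopies of the stable Gauss map $L\to U/O$, and the sheaves with invertible microstalk. The product is taken over the null-homotopies of the composite $L\to U/O\to B\Pic(\cC)$, whose second map deloops the $J$-homomorphism. The sheaf $F$ identifies the last two spaces with $\Pic(\cC)$ and $\Map(S^2,\Pic(\cC))$, related by the inclusion of constant maps. The Gauss map is null-homotopic since $w_2(S^2)=0$. Moreover, $J:\Z\times BO\to\Pic(\cC)$ is bijective on $\pi_0$, $\pi_1$ and $\pi_2$, so some null-homotopy of the Gauss map induces the one given by $F$. The fiber product is therefore
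\[
\Map(S^2,\Z\times BO)\times_{\Map(S^2,\Pic(\cC))}\Pic(\cC),
\]
which is again independent of $L$.
\end{proof}

By \cite[Theorem 1.1]{RS1}, a sphere as in (2) has a $0$-graded Morse complex $2$-family, while a sphere as in (1) has no Morse complex $2$-family at all.

\subsection{Twisted symplectic cohomology}

For a Weinstein domain $X$ and a class $\chi\in H^2(X;\C^*)=\operatorname{Hom}(H_2(X),\C^*)$, let $SH(X;\chi)$ denote symplectic cohomology over $\C$, with coefficients in the local system on the loop space transgressed from $\chi$. It is a unital ring.

\begin{itemize}
\item[(T1)] If $X'\subset X$ is a subdomain and $SH(X;\chi)=0$, then $SH(X';\chi|_{X'})=0$, because the transfer map is unital \cite{Ri}.
\item[(T2)] If $X$ is flexible, then $SH(X;\chi)=0$ \cite[Section 3]{MS}.
\item[(T3)] Let $X$ and $X'$ be simply connected Weinstein fillings of $Y$ with $c_1=0$, carrying classes $\chi$ and $\chi'$ that agree on $Y$. If $X$ is flexible, then $SH(X';\chi')=0$.
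\item[(T4)] Let $\cC$ be the derived category of $\C$. If $\Sh(X)\ne0$ for a polarization $\mathfrak p$, then $SH(X;(-1)^{w_2(\mathfrak p)})\ne0$. If $X$ is contractible and $SH(X)\neq 0$, then $\Sh(X)\ne0$.
\end{itemize}

In \cite{MS}, (T2) is phrased for twists by real $2$-forms, but the argument does not depend on the twist. The flexible domain $X\times D^*S^1$ has a Liouville embedding into the subcritical domain $X\times D^2$ that is homotopic to the inclusion, and one applies the transfer map and the K\"unneth formula.

For (T3), $Y$ is asymptotically dynamically convex by Lazarev \cite{La1}. For such $Y$, Zhou shows that vanishing of symplectic cohomology is independent of the filling, among exact fillings with $c_1=0$ in which $\pi_1(Y)$ injects, and that this holds with local systems compatible with the product \cite[Section 1.1]{Zh}. Now apply (T2).

Finally, (T4) follows from (S3), since wrapped Floer cohomology is a unital module over $SH$ \cite{Ri}, and the open-closed map is an isomorphism \cite{CDGG}.

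\section{A sphere with one cone point}\label{sec:cone}

In this section, we define a Legendrian sphere $K\subset J^1S^2\subset\partial E$ and establish three properties of it. We compute its sheaves, we show that it becomes loose when the $2$-handle of $E$ is cancelled in the standard way, and we show that two double twists unknot it.

\subsection{Definition of $K$}

Let $Z_c\subset J^1S^2$ denote the zero section at height $z=c$. We scale the embedding in $\partial E$ so that it is defined on as large a compact set as we need. Each $Z_c$ is then the zero section of a page.

Let $n$ and $q$ be the north and south poles of $S^2$. A curve $(\sigma,y,z)$ with $dz=y\,d\sigma$ can be \emph{spun} to a Legendrian surface. For each unit vector $e\in T_nS^2$, take the point $\exp_n(\sigma e)$, the covector that is $y$ times the unit tangent of this geodesic, and the height $z$. Let $K$ be obtained by spinning
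\begin{equation}\label{eq:K}
y=\sin(\sigma/2),\qquad z=-2\cos(\sigma/2),\qquad 0\le\sigma\le2\pi.
\end{equation}
This is an embedded Legendrian sphere. Its front is $\{z=\pm g(x)\}$, where $g$ is the chordal distance to $q$. In suitable coordinates near $q$ we have $g(x)=|x|$, so the two sheets meet at a cone point. The two sheets project to $S^2$ with opposite orientations, so $K$ is null-homologous in $E$.

\subsection{Sheaves on $K$}

\begin{proposition}\label{prop:Ksheaves}
\begin{enumerate}
\item If $w_2(\mathfrak p)=0$, then $\Sh(E,K)=0$ for every $\cC$.
\item If $w_2(\mathfrak p)\ne0$, then over $\C$ there is an object $F_K\in\Sh(E,K)$ whose microstalk has rank one.
\end{enumerate}
\end{proposition}

\begin{proof}
We use (S2). Let $G=\{-g(x)\le z<g(x)\}\subset S^2\times\R$. This is a contractible locally closed set, and it does not contain the cone point $v$.

(1) Let $F$ be an object. Since its support is compact, it vanishes above and below the front. Away from $v$, it is therefore the constant sheaf on $G$, with some stalk $M$, extended by zero. The covectors of $K$ at $v$ are $dz-y\,dx$ with $|y|=1$, so neither $dz$ nor $-dz$ lies in the microsupport. Hence, for small boxes $B=\{|x|<\epsilon,\ |z|<2\epsilon\}$,
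\[
\Gamma(B\cap\{z<0\};F)\simeq F_v\simeq\Gamma(B\cap\{z>0\};F).
\]
We compute both sides by projecting to $x$. On the right, the fiber of $G$ is the open subset $(0,|x|)$ of $(0,2\epsilon)$, which contributes zero. On the left, it is the closed subset $[-|x|,0)$ of $(-2\epsilon,0)$, which contributes $M$ for each $x\ne0$. Thus $M\oplus M[-1]=C^*(S^1;M)=0$, and $F=0$.

(2) The gerbe is trivial over $S^2\setminus\{q\}$ and over a disk around $q$, and the two trivializations differ by the local system with monodromy $-1$. Define $F_K$ to be the constant sheaf $\C$ on $G$ in the first trivialization, extended by zero. Away from $v$, it has microsupport $K$ and microstalk of rank one.

Near $v$, in the second trivialization, $F_K$ is a conic sheaf given by a local system $\mathcal L$ on $G$ with monodromy $-1$. Its microsupport at $v$ is the support of its Fourier--Sato transform \cite[Sections 3.7 and 5.5]{KS}. The stalk of this transform at the covector $\xi\,dx+t\,dz$ is
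\[
\Gamma_c\big(G\cap\{\xi\cdot x+tz\le0\};\mathcal L\big).
\]
If $t\le0$, the fibers over $x$ are empty or half-open intervals, so this vanishes. If $t=1$, the fiber is a non-empty closed interval exactly when $-|x|\le-\xi\cdot x<|x|$, and otherwise contributes zero. For $|\xi|>1$, these $x$ form two half-open sectors, so the stalk vanishes. For $|\xi|<1$, they form $\R^2\setminus\{0\}$, and the stalk vanishes because the monodromy is $-1$. Only covectors with $t=|\xi|$ remain, and these lie over $K$.
\end{proof}

\subsection{Cancelling the $2$-handle}

The next statement is a front projection version of the observation in \cite{MS} that one extra handle makes Maydanskiy's manifold flexible.

\begin{proposition}\label{prop:Kloose}
The sphere $K$ is loose in $\partial(E[Z_3])=S^5$.
\end{proposition}

\begin{proof}
Scaling $(y,z)$ moves $K$, in the complement of $Z_3$, into a small neighborhood of $Z_0$, and $Z_0$ becomes $U$ in $S^5$. We may also deform $g$ to be constant outside a small disk around $q$. Thus $K$ is isotopic to two nearby vertical translates of the flying saucer, whose upper sheets are joined by a cone point on the axis of symmetry.

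This front is obtained by rotating a symmetric $1$-dimensional front. Call its strands $t_2,t_1,b_2,b_1$, from top to bottom near the axis, so that $t_i$ and $b_i$ meet at cusps. The cone point appears as a crossing on the axis, with upper legs on $t_2$ and lower legs on $t_1$. The only other crossings are between $t_1$ and $b_2$, one on each side of the axis. The three crossings are the corners of an empty triangle.

Perform a symmetric Reidemeister III move that pushes $b_2$ up past the crossing on the axis. Symmetric Legendrian isotopies rotate to Legendrian isotopies of surfaces. Afterwards, on the right of the axis, $t_2$ crosses $b_2$ once and then meets it at a cusp. No other strand enters this loop, so it is a fish. We shrink it symmetrically until its chord is short. In polar coordinates the surface is the product of its profile with the zero section of $T^*S^1$, so it is loose.
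\end{proof}

\subsection{Unknotting by double twists}

\begin{proposition}\label{prop:Kunknot}
There is a Legendrian sphere $K^\flat\subset J^1S^2$ with the following properties.
\begin{enumerate}
\item $K^\flat$ is Legendrian isotopic to a standard unknot in a Darboux ball.
\item Double twists along $Z_0$ and $Z_3$ turn the pair $(\partial E,K^\flat)$ into $(\partial E,K)$. The spheres $Z_1$ and $Z_4$ are preserved, up to small vertical translations.
\item The classes of $Z_1$ and $Z_4$ form a basis of $H_2(\partial E\setminus K^\flat)$, and differ by a meridian.
\end{enumerate}
\end{proposition}

\begin{proof}
The part of $K$ in $\{|u|\le2r\}$ consists of two disks, at heights close to $2$ and $-2$. Let $\psi=\tau^{\pm2}$, with the sign chosen so that on spun surfaces $\psi$ acts by $(\sigma,y)\mapsto(\sigma-\rho'(y),y)$ for $y>0$. Define $K^\flat$ by applying $\widehat\psi$ to the upper disk only.

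Consider the map that is $\widehat\psi$ on $\{|u|\le2r,\ 0\le z\le3\}$ and the identity elsewhere. It is a contactomorphism from $\partial E$ to the manifold obtained by regluing by $\psi$ along $Z_0$ and by $\psi^{-1}$ along $Z_3$. It takes $K$ to $K^\flat$, and $\psi$ fixes the zero section. This proves (2).

The profile of $K^\flat$ has two branches over $0\le y\le1$, joined at $y=1$:
\[
\sigma_-(y)=2\arcsin y,\qquad \sigma_+(y)=2\pi-2\arcsin y-\rho'(y).
\]
Both vanish at $y=0$ and are odd near there. For small $r$, their heights satisfy $z_+(y)>z_-(y)$ when $y<1$. Hence the curves $(t\sigma,y,tz)$, $0<t\le1$, all spin to embedded Legendrian spheres. For small $t$, the sphere lies over a small disk around $n$, which we identify with a disk in $\R^2$ by $\exp_n$.

Apply the Legendre transformation $(x,y,z)\mapsto(y,-x,z-x\cdot y)$. The front becomes two graphs $w_\pm$ over the unit disk, joined along a cusp edge, with
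\[
w_+(y)-w_-(y)=t\int_{|y|}^1(\sigma_+-\sigma_-).
\]
The integrand equals $2\pi-4\arcsin y>0$ on $[r,1)$, and is at least $-4\arcsin r$ on $[0,r]$. So for small $r$ we have $w_+>w_-$ on the open disk, and the front is a flying saucer. This proves (1).

By (1), $H_2(\partial E\setminus K^\flat)$ is an extension of $H_2(\partial E)=\Z[Z_4]$ by the infinite cyclic group generated by the meridian. The cylinder $\bigcup_{1\le c\le4}Z_c$ meets $K^\flat$ once, transversally, which gives (3).
\end{proof}

\section{Weak fillings and double twists}\label{sec:weak}

In this section, we record two operations that preserve weak fillability. The first is standard.

\begin{lemma}\label{lem:handle}
Let $(W,\omega)$ be a weak filling of $Y$, and let $S\subset Y$ be a Legendrian sphere with $\int_S\omega=0$. Then $Y_-(S)$ has a weak filling with the same periods on $2$-cycles away from $S$.
\end{lemma}

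\begin{proof}
Apply (W1) with $\eta=0$ near $S$, and truncate the end at a large value of $t$. The boundary is then of contact type near $S$, so a Weinstein handle can be attached there.
\end{proof}

The second operation applies when the period on $S$ is non-zero. It uses Seidel's deformation of the squared Dehn twist \cite[Section 1]{Se}, which we recall.

Let $\beta$ be the pull-back to $T^*S^2$ of the round area form, and let $\omega_s=d\lambda+s\beta$. The action of $SO(3)$ is Hamiltonian for $\omega_s$, and the norm of its moment map is
\[
h_s=\sqrt{|u|^2+s^2}.
\]
Where $h_s\neq0$, it generates a $2\pi$-periodic flow. Fix a sign, put $H_s=\pm\rho(h_s)$ with $\rho$ as in \eqref{eq:rho}, and let $\phi_s$ be the time one map of $H_s$ with respect to $\omega_s$. It is the identity where $h_s\le r/2$ and where $h_s\ge r$. Consequently:
\begin{itemize}
\item the $\phi_s$, $|s|<r/2$, form a smooth family, and $\phi_0$ is $\tau^{2}$ or $\tau^{-2}$ according to the sign;
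\item for $s\ne0$, the Hamiltonian $H_s$ is smooth on all of $T^*S^2$, is supported in $\{|u|\le r\}$, and satisfies $|H_s|\le2\pi r$.
\end{itemize}

\begin{proposition}\label{prop:twist}
Let $(W,\omega)$ be a weak filling of $Y$, and let $S\subset Y$ be a Legendrian sphere with $\int_S\omega\ne0$. Then either double twist along $S$ has a weak filling. Its periods on $2$-cycles outside the neighborhood $N$ of $S$ are those of $\omega$, multiplied by one positive constant.
\end{proposition}

\begin{proof}
Fix a function $\kappa(z)$ supported in $(-1/2,-1/4)$ with integral $1$, and take $r$ so small that $2\pi r\max|\kappa|<1/2$.

\medskip
\noindent\textbf{Step 1:} A model for the end.

Choose a contact form $\alpha$ on $Y$ that equals $dz+\lambda$ on $N$. Since $\int_S\omega\neq0$, the class of $\omega|_Y$ is a non-zero multiple of the class of a closed form $\eta$ with $\eta=\beta$ on $N$. Apply (W1), divide the symplectic form by a large constant, and rescale $t$. We obtain a symplectic manifold with end
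\[
\big([1/2,\infty)\times Y,\ s\eta+d(t\alpha)\big),
\]
where $s\neq0$ and $|s|$ is as small as we like. Over $N$, replace the coordinate $u$ by its fiberwise multiple $tu$. The symplectic form becomes $\omega_s+dt\wedge dz$, on a region that contains $\{|u|\le r,\ |z|\le1/2,\ t\ge1/2\}$.

\medskip
\noindent\textbf{Step 2:} Moving the boundary.

Let $\Sigma$ be the hypersurface given by $t=1-\kappa(z)H_s(u)$ in this region, and by $t=1$ elsewhere. It bounds a compact symplectic manifold $W'$. In the coordinates $(u,z)$, the symplectic form restricts on $\Sigma$ to
\[
\omega_s+\kappa\,dz\wedge dH_s.
\]
Let $\phi_s^a$ be the flow of the vector field $\xi$ with $\iota_\xi\omega_s=dH_s$, and put $a(z)=\int_{-\infty}^z\kappa$. The form above is the pull-back of $\omega_s$ under
\[
\Psi(u,z)=(\phi_s^{a(z)}(u),z).
\]
The map $\Psi$ is the identity near $z=-1/2$ and for $|u|\ge r$, and it equals $\phi_s\times\mathrm{id}$ for $z\ge-1/4$. Use $\Psi$ as a chart on $z\le0$ and the identity as a chart on $z\geq0$. This shows that $\Sigma$, as a manifold with a closed $2$-form, is obtained from $(Y,d\alpha+s\eta)$ by cutting $N$ along $z=0$ and regluing by $\phi_s^{-1}\times\mathrm{id}$.

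\medskip
\noindent\textbf{Step 3:} The contact structure.

Let $(\phi_0^{-1}(u),z+f(u))$ be the strict contactomorphism that lifts $\phi_0^{-1}$. For all small $s$, including $0$, let $Y_s$ be obtained from $Y$ by regluing with
\[
(u,z)\mapsto(\phi_s^{-1}(u),z+f(u)).
\]
On $N$, the form $d\alpha+s\eta=\omega_s$ does not involve $z$, so it descends to a form $\Omega_s$ on $Y_s$. For the same reason, the shift by $f$ can be undone by a diffeomorphism that moves only $z$ and preserves the form. By Step 2, $(Y_s,\Omega_s)$ is therefore isomorphic to the boundary of $W'$ for the values of $s$ from Step 1.

On the other hand, $Y_0$ is the double twist, with a contact form $\alpha'$ such that $\Omega_0=d\alpha'$. The pairs $(Y_s,\Omega_s)$ form a smooth family. We trivialize it by diffeomorphisms that are the identity outside $N$. Then $\Omega_s=d\alpha'+O(s)$. For small $s$, it follows that $\alpha'\wedge(\Omega_s+t\,d\alpha')^2>0$ for all $t\ge0$, so $W'$ is a weak filling of $Y_0$. Outside $N$, its form restricts to $d\alpha+s\eta$, which gives the claim about periods.
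\end{proof}

\section{A non-loose sphere without sheaves}\label{sec:nonloose}

We now cancel the $2$-handle of $E$ using a loose sphere that links $K$ differently from the way $Z_3$ does.

The complement $\partial E\setminus K$ is simply connected and has $c_1=0$. By (L1), it contains a Legendrian sphere $R$, loose in this complement, with
\[
[R]=2[Z_4]-[Z_1]\in H_2(\partial E\setminus K).
\]
This class generates $H_2(E)$. So $E[R]$ is flexible and contractible, and it is $B^6$ by (L3). Define
\[
L\subset\partial(E[R])=S^5
\]
to be the image of $K$.

\begin{proposition}\label{prop:Lfilling}
The contact manifold $S^5_+(L)$ has a weak filling with non-zero period on the meridian of $L$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:Kunknot} (1) and \eqref{eq:plusU}, we have $(\partial E)_+(K^\flat)=\partial(E\natural E)$. The complement of $K^\flat$ is the complement of a $2$-sphere in this manifold. Its second homology $\Z^2$ therefore surjects onto $H_2(\partial(E\natural E))=H_2(E\natural E)=\Z^2$. By Proposition \ref{prop:Kunknot} (3), $[Z_1]$ and $[Z_4]$ form a basis of $H_2(E\natural E)$. Adding a small closed $2$-form to the symplectic form of $E\natural E$, we get a weak filling with
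\[
\int_{Z_0}\omega=\int_{Z_1}\omega=2\epsilon,\qquad \int_{Z_3}\omega=\int_{Z_4}\omega=\epsilon,\qquad\epsilon>0.
\]

Apply Proposition \ref{prop:twist} along $Z_0$, and then along $Z_3$. By Proposition \ref{prop:Kunknot} (2), we obtain a weak filling of $(\partial E)_+(K)$. Its periods on $Z_1$ and $Z_4$ are non-zero and in the ratio $2:1$. Thus the period on $R$ is zero, and the period on the meridian is not. Since $S^5_+(L)$ is the Legendrian surgery on $(\partial E)_+(K)$ along $R$, Lemma \ref{lem:handle} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loose}]
By Proposition \ref{prop:Lfilling} and (W2), $L$ is not loose in $S^5$, and hence not in $\R^5$. The polarization of $B^6=E[R]$ has $w_2=0$ on $E$. Since $R$ is loose in the complement of $K$, Lemma \ref{lem:calculus} and Proposition \ref{prop:Ksheaves} (1) give
\[
\Sh(L;\cC)\simeq\Sh(E[R],K)=\Sh(E,K)=0.
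\]
The remaining statements follow from Proposition \ref{prop:translate} (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flex}]
Let $X=B^6[L]$. Every $2$-sphere in $S^5$ is smoothly unknotted and $\pi_2(SO(3))=0$, so $X$ is diffeomorphic to $S^3\times D^3$. Any Maslov data on $X$ restrict to the standard data on $B^6$. So $\Sh(X)=0$ by Theorem \ref{thm:loose} and the argument of Lemma \ref{lem:calculus} (1).

Any Legendrian sphere $S\subset S^5$ has Thurston--Bennequin number $\pm1$ \cite{EES}. Its Reeb push-off therefore generates $H_2(S^5\setminus S)$, and so generates $H_2(S^5_\pm(S))$. By Proposition \ref{prop:twist}, $S^5_+(S)$ has a weak filling that is non-exact on the boundary if and only if $S^5_-(S)$ does. Thus $\partial X=S^5_-(L)$ has such a filling, by Proposition \ref{prop:Lfilling}.

If $X$ were flexible, (L3) would give $\partial X\cong S^5_-(S)$ for a loose sphere $S$. Then $S^5_+(S)$ would be weakly fillable, contradicting (W2).
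\end{proof}

\section{Knotted spheres with the invariants of the unknot}\label{sec:knotted}

In this section, we prove Theorem \ref{thm:unknot}. We start from an exotic Weinstein ball and alter its attaching sphere by two copies of $K$. The first copy makes the ambient domain standard, and the second removes all unwanted sheaves. The exotic ball can still be detected after twisting by the meridian class.

\subsection{The construction}\label{sec:construction}

Let $Q$ be a contractible Weinstein $6$-domain with $SH(Q)\ne0$ over $\C$. For instance, take a smooth contractible affine threefold of non-negative log Kodaira dimension \cite[Section 1.5]{Zh}. By a theorem of Lazarev \cite{La2}, every Weinstein domain of dimension at least $6$ is Weinstein homotopic to a flexible domain with one critical handle attached. So we may write
\[
Q=V[A],\qquad V\text{ flexible}.
\]
Since $Q$ is contractible, $V$ is homotopy equivalent to $S^2$, the class $a=[A]$ generates $H_2(V)$, and $c_1(V)=0$.

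Put $Z=Z_3$, and let $(E',K',Z')$ be a second copy of $(E,K,Z)$. Form
\[
P=V\natural E\natural E',\qquad A^\#=A\#K\#K'\subset\partial P,
\]
where the two $1$-handles join $A$ to $K$ and to $K'$. Then $H_2(P)$ has basis $a$, $e=[Z]$, $e'=[Z']$, and $[A^\#]=a$.

Let $O=\{|x|,|y|,|z-3|<\delta\}\subset J^1S^2\subset\partial E$ be a small Darboux box around a point of $Z$. Using (L1), choose a Legendrian sphere $R\subset\partial P$ that is loose in the complement of $A^\#\cup Z\cup Z'\cup\overline O$ and represents $e'-e\in H_2(P)$.

\begin{lemma}\label{lem:ball}
The domain $P[Z\cup A^\#\cup R]$ is deformation equivalent to $B^6$.
\end{lemma}

\begin{proof}
It is contractible, since $e$, $a$ and $e'-e$ form a basis of $H_2(P)$. The domain $P[Z]=V\natural B^6\natural E'$ is flexible. In its boundary, $A^\#$ is loose, because its summand $K$ is loose by Proposition \ref{prop:Kloose}. Finally, $R$ is loose in the complement of $Z\cup A^\#$. So the domain is flexible, and (L3) applies.
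\end{proof}

For $k\ge0$, let $U_k\subset O$ be a flying saucer that lies below height $3$, except for $k$ bumps of its upper sheet. We require that the only critical points of $z|_{U_k}$ in $\{z\ge3\}$ are $k$ non-degenerate maxima, all in $\{z>3\}$. Then $U_k$ is disjoint from $Z$. If $Z$ is ignored, lowering the bumps is a Legendrian isotopy in $O$ from $U_k$ to the standard unknot $U_0$.

\begin{definition}
Let $L_k\subset\partial(P[Z\cup A^\#\cup R])=S^5$ be the image of $U_k$.
\end{definition}

The sphere $U_0$ lies in a Darboux ball that misses all of the attaching spheres, so $L_0=U$.

\subsection{Sheaves on $L_k$}

\begin{proposition}\label{prop:Lksheaves}
For all $k$ and $\cC$, the microstalk functor $\Sh(L_k;\cC)\to\cC$ is an equivalence.
\end{proposition}

\begin{proof}
Give $P$ the polarization restricted from $B^6$, which has $w_2=0$. We remove components from the link $R\cup A^\#\cup Z\cup U_k\subset\partial P$ one at a time, using Lemma \ref{lem:calculus}.

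First, $R$ is loose in the complement of the other components, so it is invisible. Once $R$ is removed, the only part of the link in $\partial E'$ is the summand $K'$ of $A^\#$. Since $\Sh(E',K')=0$ by Proposition \ref{prop:Ksheaves} (1), $A^\#$ is invisible. As $\Sh(V)=\Sh(E')=0$, we are left with $\Sh(E,Z\cup U_k)$.

By (S2), this category consists of compactly supported sheaves on $S^2\times\R$. A vertical line that misses the front of $U_k$ crosses only the sheet $Z$, and the sheaf vanishes at both ends of the line. So $Z$ is invisible. What remains is the category of compactly supported sheaves on a flying saucer, which the microstalk identifies with $\cC$.

All three attaching spheres are invisible, so attaching the handles does not change the category. Now apply Lemma \ref{lem:ball}, (S1) and (S2).
\end{proof}

\subsection{A filling of the $(+1)$-surgery}

Let $Y_k=S^5_+(L_k)$. Surgeries along disjoint spheres commute, so we may perform the $(+1)$-surgery first. By \eqref{eq:plusU}, surgery on $U_k$ turns $\partial P$ into $\partial(P\natural E'')$, where $E''$ is a third copy of $E$, and the change takes place inside $O$. Hence $Y_k$ is the boundary of the Weinstein domain
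\[
X_k=(P\natural E'')[A^\#\cup Z\cup R].
\]

The meridian $\mu$ of $U_k$ generates $H_2(E'')$. The spheres $A^\#$, $R$, $Z'$ and $Z_4$ miss $O$, so they keep their classes $a$, $e'-e$, $e'$ and $e$. The cylinder from $Z=Z_3$ to $Z_4$ meets $U_k$ transversally at the $k$ maxima, always with the same sign. So, orienting $\mu$ suitably, we have $[Z]=e-k\mu$. It follows that $X_k$ is simply connected, that $c_1(X_k)=0$ and $H_3(X_k)=0$, and that
\begin{equation}\label{eq:homology}
H_2(Y_k)\cong H_2(X_k)=\Z\mu,\qquad e=e'=k\mu.
\end{equation}
For $\zeta\in\C^*$, let $\chi_\zeta$ denote the class with $\chi_\zeta(\mu)=\zeta$.

\begin{proposition}\label{prop:nonvanish}
If $\zeta^k=-1$, then $SH(X_k;\chi_\zeta)\ne0$.
\end{proposition}

\begin{proof}
Since $A^\#$ misses $O$, the domain $Q^\#=P[A^\#]$ is a subdomain of $X_k$. It is homotopy equivalent to a wedge of two $2$-spheres, representing $e$ and $e'$. By \eqref{eq:homology}, $\chi_\zeta$ takes the value $-1$ on both. Give $Q^\#$ the polarization $\mathfrak p$ with $w_2(\mathfrak p)$ non-zero on $e$ and on $e'$, so that $\chi_\zeta$ restricts to $(-1)^{w_2(\mathfrak p)}$. By (T1) and (T4), it suffices to show that $\Sh(Q^\#)\ne0$ over $\C$.

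The class $a$ vanishes in $Q^\#$. So $\mathfrak p|_V$ has $w_2=0$, and it agrees with the polarization restricted from $Q$. By (T4), there is a non-zero object of $\Sh(Q)$. By Lemma \ref{lem:calculus} (1), it gives a non-zero $F\in\Sh(V,A)$ whose local system on $A$ is constant, say with stalk $M$.

Let $F_K$ and $F_{K'}$ be the objects from Proposition \ref{prop:Ksheaves} (2), shifted so that their microstalks are $\C$. By Lemma \ref{lem:calculus} (2), the objects $F$, $M\otimes F_K$ and $M\otimes F_{K'}$ glue to a non-zero object of $\Sh(P,A^\#)$. Its local system on $A^\#$ is the tensor product of $M$ with a local system of rank one. This is constant because $A^\#$ is a $2$-sphere. So the object extends over the handle, by Lemma \ref{lem:calculus} (1).
\end{proof}

\subsection{Other fillings of the $(+1)$-surgery}

\begin{proposition}\label{prop:vanish}
Let $W$ be a simply connected Weinstein filling of $Y_k$ such that $c_1(W)=0$ and $H_2(Y_k)\to H_2(W)$ is an isomorphism. If $\zeta^k=1$, then $SH(W;\chi_\zeta)=0$.
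\end{proposition}

\begin{proof}
The sphere $Z'$ survives in $Y_k$. We claim that $X_k[Z']$ is flexible. To see this, attach its four handles to $P\natural E''$ in the following order.
\begin{enumerate}
\item The handle along $Z'$ turns the summand $E'$ into $B^6$.
\item The sphere $Z$ is loose by (L2). Indeed, the belt sphere of the $2$-handle of $E$ is the boundary of $D^*_xS^2\times D^2$. We can choose $x$ so that it misses $O$ and the $1$-handle, and it meets $Z$ once, transversally.
\item The sphere $A^\#$ is loose, by Proposition \ref{prop:Kloose} applied to $K'$. The loose chart lies in the summand $\partial(E'[Z'])$, which is disjoint from $Z$ and $O$.
\item The sphere $R$ was chosen to be loose in the complement of $A^\#\cup Z\cup Z'\cup\overline O$.
\end{enumerate}

The domains $W[Z']$ and $X_k[Z']$ are simply connected fillings, with $c_1=0$, of the same contact manifold. By \eqref{eq:homology}, $\chi_\zeta([Z'])=\zeta^k=1$. So $\chi_\zeta$ extends from $Y_k$ over the cobordism given by the handle along $Z'$. This defines classes on $W[Z']$ and $X_k[Z']$ that agree on the boundary. By (T3), the twisted symplectic cohomology of $W[Z']$ vanishes, and by (T1) so does that of $W$.
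\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unknot}]
Properties (1)--(3) follow from Propositions \ref{prop:Lksheaves} and \ref{prop:translate} (2). For (4), the standard unknot $U_k$ bounds a Lagrangian disk in $P$, and the handles are attached away from its boundary.

Let $\nu$ be the $2$-adic valuation, with $\nu(0)=\infty$. Suppose that $L_k$ and $L_l$ are Legendrian isotopic, where $k,l\geq0$ and $\nu(l)<\nu(k)$. Then $Y_k$ and $Y_l$ are contactomorphic, so $X_l$ is a filling of $Y_k$ as in Proposition \ref{prop:vanish}. The contactomorphism matches the two meridian classes up to sign, by \eqref{eq:homology}.

Let $\zeta$ be a primitive root of unity of order $2^{\nu(l)+1}$. Since $\zeta^{\pm k}=1$, Proposition \ref{prop:vanish} gives $SH(X_l;\chi_\zeta)=0$. Since $\zeta^l=-1$, this contradicts Proposition \ref{prop:nonvanish}.

Hence the Legendrian isotopy class of $L_k$ determines $\nu(k)$. In particular, no $L_k$ with $k\ge1$ is isotopic to $L_0=U$, and the spheres $L_{2^j}$ are pairwise non-isotopic.
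\end{proof}

\end{document}
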